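# The eigenvectors of a Gaussian Toeplitz matrix are fractal

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sen and Virág conjectured that every eigenvector of an $n\times n$ random symmetric Toeplitz matrix is localized on $n^{o(1)}$ Fourier modes. We disprove this. For Gaussian entries, we show that a typical eigenvector is spread over at least $n^{c}$ and at most $n^{1-c}$ modes. It is therefore neither localized nor fully delocalized, as was observed numerically by Bogomolny and Giraud.

## 1. Introduction

Let $a_0,a_1,\dots$ be independent standard Gaussians and let $T_n=(a_{|i-j|})_{0\le i,j<n}$. The spectrum is almost surely simple, since the discriminant is a nonzero polynomial in the entries. Let $v_1,\dots,v_n$ be real orthonormal eigenvectors. We identify a vector with the polynomial having those coefficients, and define unit vectors
$$\psi_j(x)=(2n)^{-1/2}v_j(e^{-\pi ix/n}),\qquad x\in\mathbb Z_{2n}.$$

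Sen and Virág [SV2] represent $T_n$, up to scaling and an $n$-dimensional kernel, as $\mathbf P\mathbf D^\dagger\mathbf P$. Here $\mathbf D^\dagger$ is a random diagonal matrix and $\mathbf P$ is a projection whose entries decay like $1/|x-x'|$. The $\psi_j$ are the eigenvectors of this matrix with nonzero eigenvalue. Conjecture 2 of [SV2], posed both for Gaussian and for general entries, says that with high probability every eigenvector has $1-o(1)$ of its mass on a set of size $n^{o(1)}$.

### Previous results

The limiting eigenvalue distribution was found by Bryc, Dembo and Jiang [BDJ] and by Hammond and Miller [HM]. It has a bounded density [SV1]. The top eigenvalue was determined to leading order in [SV2], and the norm of rectangular matrices in [O].

Bogomolny and Giraud [B, BG] found numerically that the Fourier-space eigenvectors have nontrivial fractal dimensions. This agrees with the physics prediction that hopping of order $1/|x-x'|$ is critical for localization in one dimension [L, M+]. I know of no earlier rigorous result on localization or delocalization of the bulk $\psi_j$.

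Results for related models do not cover critical hopping at fixed coupling.

- Strong-disorder localization is known for hopping that decays with a power larger than the dimension [AM, JS]. The existence of a model in which it fails at the critical power is conjectured in [JS].
- The delocalization theorem for power-law band matrices in [FYY] assumes, at the critical power, a bandwidth of at least $n^\varepsilon$.
- Eigenvectors of intermediate size are known in the Rosenzweig–Porter model [vSW], where the coupling is tuned to be a power of $n$.

### New results

**Theorem 1.** For every $\varepsilon>0$ there is $c>0$ such that the following holds for all large $n$. With probability at least $1-\varepsilon$, all but $\varepsilon n$ indices $j$ have both of these properties:

1. every $S\subset\mathbb Z_{2n}$ with $|S|\le n^c$ satisfies $\sum_{x\in S}|\psi_j(x)|^2\le\varepsilon$;
2. some $S\subset\mathbb Z_{2n}$ with $|S|\le n^{1-c}$ satisfies $\sum_{x\in S}|\psi_j(x)|^2\ge1-\varepsilon$.

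In particular, fix any sequence $s_n=n^{o(1)}$. With high probability, all but $o(n)$ eigenvectors put mass $o(1)$ on every set of size $s_n$. So the localization conjecture fails for almost all eigenvectors.

Theorem 1 follows from a pointwise statement. Let $\mathbb Q_n$ be the law of $(T_n,j,\theta)$, where $j$ is uniform and $\theta$ is then sampled from $|v_j(e^{i\theta})|^2\,d\theta/2\pi$.

**Theorem 2.** For every $\varepsilon>0$ there is $c>0$ such that, for all large $n$,
$$\mathbb Q_n\big(n^c\le|v_j(e^{i\theta})|^2\le n^{1-c}\big)\ge1-\varepsilon .$$

The proof uses Gaussian entries and gives no numerical value for $c$. It does not address the eigenvalue conjectures of [SV2].

### Method

Fix a real energy and view a boundary column of the resolvent as a polynomial $F$. Zoom in on the unit circle at a random point and a random scale; averaging over scales is a device from fractal geometry, as in [HS]. In the limit one obtains a random holomorphic function with a growth exponent $\gamma\in[0,\frac12]$. The main task is to exclude both endpoints.

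Toeplitz algebra alone cannot do this, since circulant matrices are Toeplitz and their eigenvectors are Fourier modes. We use two probabilistic facts.

- Restricting the matrix to polynomials that vanish at a prescribed point asymptotically preserves the ensemble (Section 3).
- The limiting resolvent is indefinite (Section 4).

Section 5 combines these with function theory to prove $0<\gamma<\frac12$. Section 6 returns to eigenvectors.

We use the following classical facts. Write $N(A)$ for the number of eigenvalues of $A$ below $E$, and $\|A\|_1$ for the trace norm.

- **Boole's identity.** For a finitely supported probability measure $\mu$, the set $\{E:|\int(\lambda-E)^{-1}d\mu|>x\}$ has measure $2/x$.
- **Spectral averaging** [SW]. For Hermitian $A$, $u\ne0$ and $\Phi\ge0$, we have $\int_{\mathbb R}\langle u,\Phi(A+puu^*)u\rangle\,dp=\int_{\mathbb R}\Phi(E)\,dE$.
- **Lidskii's inequality.** For Hermitian matrices of equal size, $\int|N(A)-N(B)|\,dE\le\|A-B\|_1$.
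- **Cartan's identity** [Ha]. If $\Psi$ is meromorphic in the disc and $\Psi(0)=0$, its Nevanlinna characteristic is the average of its counting functions $N(r,e^{i\varphi})$ over $\varphi$. A function of bounded characteristic is a quotient of bounded holomorphic functions, so it has finite nontangential limits almost everywhere.
- **Kesten's lemma** [K]. The partial sums $S_m$ of a stationary sequence satisfy $\liminf S_m/m>0$ almost surely on $\{S_m\to\infty\}$.

## 2. The resolvent and its scaling limits

### 2.1. Setup

Changing $a_0$ does not change the eigenvectors, so from now on $a_0$ has variance $2$. Put $H=H_n=n^{-1/2}T_n$, with eigenvalues $\lambda_j$. The circle $\mathbb T$ carries normalized Lebesgue measure, and inner products are linear in the second variable. Then $H$ is the compression to polynomials of degree $<n$ of multiplication by
$$W(e^{i\theta})=n^{-1/2}\sum_{|l|\le3n}a_{|l|}e^{il\theta}.$$
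For deterministic $u$ we have $\mathbb E\|Wu\|^2\le14\|u\|^2$.

The involution $Jv(\omega)=\omega^{n-1}v(1/\omega)$ commutes with $H$. Fix $\sigma=\pm1$ and work in the complex space $V=V_n=\{v:Jv=\sigma v\}$ of polynomials of degree $<n$. Define $\kappa_\omega\in V$ by $\langle\kappa_\omega,v\rangle=v(\omega)$. Then
$$\langle\kappa_\omega,\kappa_{\omega'}\rangle=\tfrac12\sum_{l=0}^{n-1}\big(\omega^l\,\overline{\omega'}^{\,l}+\sigma\,\omega^l\,\overline{\omega'}^{\,n-1-l}\big).\tag{2.1}$$

Fix $E_0\ge1$. Let $E$ be uniform on $[-E_0,E_0]$ and $\theta$ uniform on $[0,2\pi)$, independent of each other and of the entries. Constants may depend on $E_0$ and on fixed points or compact sets. The symbols $O_P$ and $o_P$ denote bounds in probability. Put $R=(H-E)^{-1}$ and
$$G(\omega,\omega')=\langle\kappa_\omega,R\kappa_{\overline{\omega'}}\rangle=\sum_{v_j\in V}\frac{v_j(\omega)v_j(\omega')}{\lambda_j-E},\qquad F(\omega)=G(\omega,0).$$

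**Lemma 2.1.** (a) Let $A$ be a fixed finite-rank self-adjoint operator. Averaging over $E$,
$$\mathbb E|\langle u,(A-E)^{-1}v\rangle|^{1/2}\le C(\|u\|\|v\|)^{1/2}.$$
In finite dimensions, also $\mathbb E\|B(A-E)^{-1}v\|^{1/2}\le C(\|B\|_{HS}\|v\|)^{1/2}$.

(b) Let $u_1,\dots,u_m$ be deterministic and orthonormal. Then $\Gamma=(\langle u_i,Ru_j\rangle)$ is a.s. invertible, and $\mathbb E|(\Gamma^{-1})_{ij}|^{1/2}\le C$ uniformly in $m$.

*Proof.* The first bound follows from Boole's identity and polarization. For the second, take $u=B^*\eta$ with $\eta$ a standard complex Gaussian vector, and average over $\eta$.

For (b), let $P'$ project onto the orthogonal complement of the $u_i$. Schur's formula gives
$$(\Gamma^{-1})_{ij}=\langle u_i,(H-E)u_j\rangle-\langle P'Hu_i,(P'HP'-E)^{-1}P'Hu_j\rangle.$$
Now apply (a) and $\mathbb E\|Hu_i\|^2\le14$. ∎

The next lemma is the Christoffel–Darboux formula. Put $X(\omega)=\omega+\omega^{-1}$.

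**Lemma 2.2.** There is a rational function $\mathcal S$ such that
$$(X(\omega)-X(\omega'))\,G(\omega,\omega')=F(\omega)F(\omega')\,(\mathcal S(\omega)-\mathcal S(\omega')).\tag{2.2}$$

*Proof.* The bilinear form $q(u,v)=u^{\mathsf T}(H-E)v$ satisfies $q(G(\cdot,\omega),v)=v(\omega)$ on $V$. Multiplication by $X$ maps $\{v\in V:v(0)=0\}$ into $V$ and is $q$-symmetric there.

Let $G_0(\omega,\omega')=G(\omega,\omega')-F(\omega)F(\omega')/F(0)$, which vanishes at $\omega=0$. Then
$$q\big(G_0(\cdot,\omega),XG_0(\cdot,\omega')\big)=X(\omega)G_0(\omega,\omega')-F(\omega)p(\omega')$$
for a polynomial $p$. The left side is symmetric in $\omega$ and $\omega'$. This gives (2.2) with $\mathcal S=X/F(0)-p/F$. ∎

For three points, with the evident abbreviations, (2.2) implies
$$(X_1-X_2)G_{12}F_3+(X_2-X_3)G_{23}F_1+(X_3-X_1)G_{31}F_2=0.\tag{2.3}$$

### 2.2. Zooming in

Let $\mathbb H$ be the upper half-plane. For $y>0$, set $\omega(z)=e^{i(\theta+yz)}$ if $\operatorname{Im}z\ge0$, and $\omega(z)=\overline{\omega(\bar z)}$ if $\operatorname{Im}z<0$. In both cases $X(\omega(z))=2\cos(\theta+yz)$. Define
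$$f_n(z)=\frac{F(\omega(z))}{|F(\omega(i))|},\qquad g_n(z,w)=y\,G(\omega(z),\omega(w)).$$

Suppose $1/n\le y\le1$, and let $z,w$ range over a compact subset of $\mathbb C\setminus\mathbb R$. Then $y\|\kappa_{\omega(z)}\|^2\asymp1$. Indeed, for $\omega=\omega'$ of modulus $e^{-u}$, the second sum in (2.1) is at most $n\sinh u/\sinh nu$ times the first in absolute value. Lemma 2.1 gives
$$\mathbb E|g_n(z,w)|^{1/2}+\mathbb E|g_n(w,\bar w)|^{-1/2}\le C.\tag{2.4}$$
Applying (2.3) at $z,w,\bar w$ gives
$$\left|\frac{F(\omega(z))}{F(\omega(w))}\right|\le\frac{C}{|\sin(\theta+y\operatorname{Re}w)|}\cdot\frac{|g_n(z,w)|+|g_n(z,\bar w)|}{|g_n(w,\bar w)|}.\tag{2.5}$$
When $y=1/n$, both bounds also hold for $z=0$, because $\|\kappa_\omega\|^2\le n$ on $\mathbb T$. Using (2.5) in both directions, we get
$$\mathbb E\log^2|f_n(z)|\le C.\tag{2.6}$$

Now put $L=\log n$ and $y=e^{-t}$, where $t$ is independent and uniform on $[\beta_0L,\beta_1L]$. We use two ranges:

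- the *full* range, $(\beta_0,\beta_1)=(0,1)$;
- the *mesoscopic* range, $(\beta_0,\beta_1)=(\frac1{50},\frac1{25})$.

By (2.4), (2.5) and subharmonicity of $|g_n|^{1/2}$ in each variable, the pairs $(f_n,g_n)$ are tight for locally uniform convergence off the real axis. A **limit** means a subsequential limit $(f,g)$ in law.

Every limit satisfies (2.4) and (2.6). Moreover $|f(i)|=1$, $g$ is symmetric, and both functions commute with complex conjugation. Since $y\|\kappa_{\omega(z)}\|^2\le y+1/(2|\operatorname{Im}z|)$, we have
$$\mathbb E|g(z,w)|^{1/2}\le C|\operatorname{Im}z\operatorname{Im}w|^{-1/4},\tag{2.7}$$
with $C$ independent of $z$ and $w$.

Identity (2.3) passes to the limit, with $X$ replaced by $z$. Hence the meromorphic function
$$s(z)=\frac{(z+i)g(z,-i)}{f(z)f(-i)}-i\,g(i,-i)$$
satisfies $s(\bar z)=\overline{s(z)}$ and
$$g(z,w)=f(z)f(w)\frac{s(z)-s(w)}{z-w},\qquad \hat g(z):=\operatorname{Im}z\;g(z,\bar z)=|f(z)|^2\operatorname{Im}s(z).\tag{2.8}$$
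At any fixed point, $f$ and $\operatorname{Im}s$ are a.s. nonzero.

For $p>0$ and $q\in\mathbb R$, replacing $(\theta,y)$ by $(\theta+qy,py)$ changes their joint law by $o(1)$ in total variation. So the law of a limit is invariant under
$$(f,g)\longmapsto\Big(\frac{f(pz+q)}{|f(pi+q)|},\ p\,g(pz+q,pw+q)\Big).\tag{2.9}$$
This map sends $s$ to an increasing real affine function of $s(pz+q)$. Throughout, we write $z_m=ie^{-m}$ for $m\in\mathbb Z$.

### 2.3. The exponent

The next lemma is analogous to the formula of Deroin and Dujardin [DD] relating a Lyapunov exponent to a degree.

**Lemma 2.3.** For every limit, $m^{-1}\log|f(z_m)|$ converges a.s. and in $L^1$, as $m\to\pm\infty$, to one random variable $\gamma$. It is invariant under (2.9) and lies in $[0,\frac12]$. Almost surely, $\gamma=0$ if and only if $f$ has no zeros.

*Proof.* The increments of $\log|f(z_m)|$ are stationary and integrable, so Birkhoff's theorem gives the convergence. The variable $\log|f(pz_m+q)/f(z_m)|$ has the law of $\log|f(pi+qe^m)|$, which is bounded in $L^2$ as $m\to-\infty$. Thus $\gamma$ is invariant.

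For an invariant event $\mathcal E$, put $u(z)=\mathbb E[1_{\mathcal E}\log|f(z)|]$ on $\mathbb H$. This function is locally bounded and satisfies $u(pz+q)=u(pi+q)+u(z)$. Therefore
$$\mathbb E[1_{\mathcal E}\log|f(z)|]=-\mathbb E[1_{\mathcal E}\gamma]\,\log\operatorname{Im}z.\tag{2.10}$$
Taking the distributional Laplacian, the zeros of $f$, counted on $\mathcal E$, have intensity $\mathbb E[1_{\mathcal E}\gamma]/(2\pi(\operatorname{Im}z)^2)$. The choices $\mathcal E=\{\gamma\le0\}$ and $\mathcal E=\{f\text{ has no zeros}\}$ give $\gamma\ge0$ and the equivalence.

Finally, the limiting form of (2.3) gives
$$2|g(i,-i)f(z)|\le|(z+i)g(z,-i)|+|(z-i)g(z,i)|.$$
By (2.4), (2.7) and Cauchy–Schwarz,
$$\sup_{m\ge0}\mathbb E\big(e^{-m/2}|f(z_m)|\big)^{1/4}<\infty.\tag{2.11}$$
Hence $\gamma\le\frac12$. ∎

**Lemma 2.4.** For a mesoscopic limit, a.s. every zero of $f$ in $\mathbb H$ is a pole of $s$.

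*Proof.* Let $\chi_j(z)=(z-i)^j/(z+i)^{j+1}$ for $j\ge0$. Define $u_j\in V$ by the expansion $\sqrt y\,v(\omega(z))=\sum_j\chi_j(z)\langle u_j,v\rangle$ on $\mathbb H$. By (2.1), locally uniformly,
$$y\langle\kappa_{\omega(z)},\kappa_{\omega(w)}\rangle\to\frac{i}{2(z-\bar w)}=\sum_j\chi_j(z)\overline{\chi_j(w)}.$$
Thus $\langle u_j,u_l\rangle\to\delta_{jl}$.

Write $g(z,\bar w)=\sum\Gamma_{jl}\chi_j(z)\overline{\chi_l(w)}$. The $\Gamma_{jl}$ are limits in law of $\langle u_j,Ru_l\rangle$. By Lemma 2.1 and Fatou's lemma, $\mathbb E|\Gamma_{jl}|^{1/2}\le C$, and the $m\times m$ section $\Gamma^{(m)}$ satisfies $\mathbb E\|(\Gamma^{(m)})^{-1}\|^{1/2}\le Cm^2$. By Borel–Cantelli, the entries and these inverse norms a.s. grow at most polynomially.

It follows that $\Gamma$ annihilates no nonzero exponentially decaying sequence $x$. Indeed, if $\Gamma x=0$, then $\Gamma^{(m)}(x_l)_{l<m}$ is exponentially small in $m$, and hence so is $(x_l)_{l<m}$.

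If $f(\alpha)=0$ and $s$ is regular at $\alpha$, then $g(\cdot,\bar\alpha)\equiv0$ by (2.8). Then $x_l=\overline{\chi_l(\alpha)}$ would be such a sequence. ∎

### 2.4. Summing over scales

Put $\omega_t=e^{i\theta-e^{-t}}$ and $\xi(t)=\log|F(\omega_t)|$.

**Lemma 2.5.** (a) We have $\xi(0)=O_P(1)$ and $\log|F(e^{i\theta})|=\xi(L)+O_P(1)$.

(b) Let $\mathcal T$ consist of the integers in $[0,L]$ and boundedly many other points of $[0,L]$, chosen independently of $(H,E,\theta)$. Uniformly over $t\le t'$ in $\mathcal T$,
$$-o_P(L)\le\xi(t')-\xi(t)\le\tfrac12(t'-t)+o_P(L).$$

(c) Suppose that every mesoscopic limit has $0<\gamma<\frac12$ a.s. Then for each $\varepsilon>0$ there is $c>0$ such that, for large $n$,
$$\mathbb P\big(n^c\le|F(e^{i\theta})|\le n^{1/2-c}\big)\ge1-\varepsilon.\tag{2.12}$$

*Proof.* (a) The positive parts of $\xi(0)$ and of $\log|F(e^{i\theta})|-\xi(L)$ have bounded means, by (2.4) and (2.5). Circular means of $\log|F|$ increase with the radius. So the first variable has mean at least $\mathbb E\log|F(0)|\ge-C$, and the second has nonnegative mean. Both are therefore bounded in $L^1$.

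(b) For an integer $\ell\ge1$, put $\xi_\ell(t)=\ell^{-1}\int_t^{t+\ell}\xi$. By (2.6), $\mathbb E|\xi_\ell(t)-\xi(t)|^2\le C_\ell$. Hence $\max_{\mathcal T}|\xi_\ell-\xi|=O_P(\sqrt L)$.

The derivative $\xi_\ell'(t)$ equals $\ell^{-1}\log|f_n(z_\ell)|$ at scale $y=e^{-t}$. These variables are uniformly integrable. Along a subsequence defining a limit, every Lipschitz $\Phi$ therefore satisfies
$$\lim_{\ell\to\infty}\lim_{n}\frac1{(\beta_1-\beta_0)L}\int_{\beta_0L}^{\beta_1L}\mathbb E\Phi(\xi_\ell'(t))\,dt=\mathbb E\Phi(\gamma).\tag{2.13}$$
Use the full range and $\Phi=\operatorname{dist}(\cdot,[0,\frac12])$. The right side is zero, which proves (b) along the subsequence. Every subsequence has such a further subsequence, so (b) follows.

(c) Let $\Delta_n$ be the increment of $\xi$ over the mesoscopic range, divided by the length of that range. Apply Jensen's inequality and (2.13) to the convex function $\operatorname{dist}(\cdot,[2\delta,\frac12-2\delta])$. Along any subsequence defining a mesoscopic limit,
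$$\limsup_n\mathbb P\big(\Delta_n\notin[\delta,\tfrac12-\delta]\big)\le2\,\mathbb P\big(\gamma\notin[2\delta,\tfrac12-2\delta]\big).$$
The right side tends to $0$ with $\delta$. Hence there are no sequences $n_r\to\infty$ and $\delta_r\to0$ along which the probability on the left stays above $\varepsilon/2$. So one $\delta>0$ works for all large $n$. Use (a) and (b) on the remaining scales to get (2.12) with $c=\delta/100$. ∎

## 3. Prescribing a zero preserves the ensemble

For $\alpha\in\mathbb H$ with $\operatorname{Re}\alpha\ne0$, define on $\mathbb H$
$$f_\alpha(z)=\frac{z-\bar\alpha}{z-\alpha}\Big(f(z)-\frac{g(z,\bar\alpha)}{g(\alpha,\bar\alpha)}f(\alpha)\Big),\qquad \rho_\alpha(z)=\operatorname{Im}z\,\frac{|g(z,\bar\alpha)|^2}{g(\alpha,\bar\alpha)}.$$

**Proposition 3.1.** Every mesoscopic limit $(f,g)$ can be coupled with a mesoscopic limit $(f^\flat,g^\flat)$ so that, almost surely, $f_\alpha$ is a nonnegative constant multiple of $f^\flat$ on $\mathbb H$, and
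$$\hat g^\flat(z)=\Big|\frac{z-\bar\alpha}{z-\alpha}\Big|^2\big(\hat g(z)-\rho_\alpha(z)\big).$$

*Proof.* Condition on $(\theta,y)$, and recall that $y\ge n^{-1/25}$. All estimates are uniform in this conditioning. Let $\mathcal H^2$ be the Hardy space, $\mathsf P$ its orthogonal projection in $L^2(\mathbb T)$, and $\mathsf k_\omega$ its reproducing kernel. Put
$$\zeta=\omega(\alpha),\qquad b(\omega)=\frac{\omega-\zeta}{1-\bar\zeta\omega},\qquad B(\omega)=\omega^{n-2}\,b(\omega)\,\frac{\omega-\bar\zeta}{1-\zeta\omega}.$$
Define $J_Bw(\omega)=\omega^{-1}B(\omega)w(1/\omega)$. This unitary involution maps $\mathcal H^2$ onto $(B\mathcal H^2)^\perp$. The space
$$V_B=\{w\in\mathcal H^2:J_Bw=\sigma w\}$$
has orthogonal projection $P_1=(\mathsf P-B\mathsf P\bar B)(1+\sigma J_B)/2$. Direct substitution shows that $bV_{n-2}\subset V_B$.

*Step 1: a change of variable.* On the annulus $\mathcal A=\{|\zeta|^{1/2}\le|\omega|\le|\zeta|^{-1/2}\}$, define
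$$\phi(\omega)=\omega\left(\frac{(1-\zeta/\omega)(1-\bar\zeta/\omega)}{(1-\zeta\omega)(1-\bar\zeta\omega)}\right)^{1/n},$$
taking the principal root of each factor. The fraction has modulus $\asymp1$ on $\mathcal A$. We have
$$\phi^n=B,\qquad\phi(1/\omega)=1/\phi(\omega),\qquad|\phi(\omega)-\omega|+|\phi'(\omega)-1|\le C/(ny).\tag{3.1}$$
On the circle, $\phi(e^{i\vartheta})=e^{ih(\vartheta)}$ for an odd diffeomorphism $h$. The operator $Uv=\sqrt{\phi'}\,(v\circ\phi)$ is unitary on $L^2(\mathbb T)$. By (3.1), it conjugates multiplication by $\omega^n$ to multiplication by $B$, and $J$ to $J_B$.

It is well known that $U\mathsf PU^*-\mathsf P$ is smoothing [PS]; we need a quantitative form. Changing variables in the Cauchy integral shows that its kernel with respect to $d\omega'/2\pi i$ is
$$\frac{\sqrt{\phi'(\omega)}\sqrt{\phi'(\omega')}}{\phi(\omega')-\phi(\omega)}-\frac1{\omega'-\omega}.$$
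By (3.1), this is holomorphic on $\mathcal A\times\mathcal A$ and bounded by $C/(ny|\omega-\omega'|)$. By the maximum principle, it is at most $C/(ny^2)$ when both variables lie in an annulus of half the width. Its Laurent coefficients are thus at most $Cn^{-1}y^{-2}e^{-cy(|l|+|l'|)}$.

Let $P_2$ be the projection onto $UV_n$. It is given by the formula for $P_1$ with $\mathsf P$ replaced by $U\mathsf PU^*$. Therefore
$$P_1-P_2=\sum_r\epsilon_r\,u_rw_r^*,\qquad\sum_r\epsilon_r^{1/4}\le C(ny^{10})^{-1/4},\tag{3.2}$$
with $\epsilon_r\ge0$ and deterministic unit vectors $u_r,w_r$. In particular, $\dim V_B=\dim V_n=\dim V_{n-2}+1$ for large $n$.

*Step 2: the law of the transported matrix.* Let $\tilde H$ be the compression of $U^*WU=W\circ\phi^{-1}$ to polynomials of degree $<n$. It is a real symmetric Toeplitz matrix. We claim that its law is within $o(1)$ of the law of $H_n$ in total variation.

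Let $c_0=1$ and $c_l(\vartheta)=\sqrt2\cos l\vartheta$. The entries of $\sqrt n\tilde H$, with the diagonal entry divided by $\sqrt2$, are the centered Gaussians
$$\sqrt{n/2}\int W\cdot(c_l\circ h)\,h'\,\frac{d\vartheta}{2\pi},\qquad0\le l<n.$$
Their covariance matrix is the Gram matrix of the functions $(c_l\circ h)h'$, truncated to frequencies in $[-3n,3n]$.

These functions extend holomorphically to $\mathcal A$ with bound $C|\zeta|^{-n/2}$. So the truncation error is $O(y^{-1/2}e^{-cny})$ in $L^2$. Without truncation, the Gram matrix is a compression of multiplication by $h'\circ h^{-1}=1+O(1/(ny))$.

The covariance therefore differs from the identity by $O(n^{-1/2}y^{-1})=o(1)$ in Hilbert–Schmidt norm. The Gaussian relative entropy formula and Pinsker's inequality prove the claim.

*Step 3: comparison of resolvents.* For a finite-dimensional $\mathcal V\subset\mathcal H^2$ with projection $P$, put
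$$\mathcal K_{\mathcal V}(\omega,\omega')=\langle P\mathsf k_\omega,(PWP-E)^{-1}P\mathsf k_{\omega'}\rangle.$$
This is the reproducing kernel of $\mathcal V$ for the a.s. nondegenerate Hermitian form $\int\bar uv\,(W-E)$.

Let $\tilde G,\tilde F$ be built from $\tilde H$. Then $\tilde G(\omega,\overline{\omega'})$ is the same expression with $P=P_2$ and with $U\mathsf k$ in place of $\mathsf k$.

Suppose $|\omega|,|\omega'|\le1-cy$. Then $\|\mathsf k_\omega\|\le Cy^{-1/2}$ and $\|U\mathsf k_\omega-\mathsf k_\omega\|\le Cn^{-1}y^{-3}$. By (3.2),
$$P_1WP_1-P_2WP_2=(P_1-P_2)WP_1+P_2W(P_1-P_2)$$
is a sum of rank-one operators of norms at most $\epsilon_r\|Ww_r\|$ and $\epsilon_r\|Wu_r\|$.

Insert this sum into the resolvent identity. Each term is a product of two resolvent matrix elements, so its $\frac14$-moment is bounded by Cauchy–Schwarz and Lemma 2.1(a). The same lemma bounds the effect of changing the outer vectors. Summing the $\frac14$-moments gives
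$$\mathcal K_{V_B}(\omega,\omega')=\tilde G(\omega,\overline{\omega'})+O_P(n^{-1}y^{-11})=\tilde G(\omega,\overline{\omega'})+O_P(n^{-1/2}).\tag{3.3}$$

*Step 4: conclusion.* The estimates above show that $P_1\mathsf k_\zeta\ne0$. By counting dimensions, $bV_{n-2}=\{w\in V_B:w(\zeta)=0\}$. Since $|b|=1$ on $\mathbb T$,
$$b(\omega)\overline{b(\omega')}\,\mathcal K_{V_{n-2}}(\omega,\omega')=\mathcal K_{V_B}(\omega,\omega')-\frac{\mathcal K_{V_B}(\omega,\zeta)\,\mathcal K_{V_B}(\zeta,\omega')}{\mathcal K_{V_B}(\zeta,\zeta)}.\tag{3.4}$$
Up to the factor $\sqrt{n/(n-2)}$, the kernel $\mathcal K_{V_{n-2}}$ is the resolvent kernel of $H_{n-2}$ at energy $E\sqrt{n/(n-2)}$. This change of energy, and the change from $\log n$ to $\log(n-2)$, cost $o(1)$ in total variation.

Pass to a further subsequence along which the rescaled pairs for $\tilde H$ and $H_{n-2}$ converge jointly. By Step 2 the first limit has the law of $(f,g)$. Call the second $(f^\flat,g^\flat)$.

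In (3.4), take $\omega=\omega'=\omega(z)$ and multiply by $y\operatorname{Im}z$. With (3.3), this gives the formula for $\hat g^\flat$.

Next take $\omega=\omega(z)$ and $\omega'=0$, and divide by $|\tilde F(\omega(i))|$. This divisor is at least $n^{-o_P(1)}$ by Lemma 2.5(a,b), so the errors from (3.3) still tend to zero. Also $b(\omega(z))\overline{b(0)}\to(z-\alpha)/(z-\bar\alpha)$. The ratio of the two normalizing constants is tight, as one sees at $z=i$. A last passage to a subsequence gives the statement about $f_\alpha$. ∎

## 4. The limit is indefinite

**Proposition 4.1.** For every mesoscopic limit, $s$ is a.s. nonconstant on $\mathbb H$.

If $s$ is constant on $\mathbb H$, then by (2.8) the Hermitian kernel $g(z,\bar w)$ on $\mathbb C\setminus\mathbb R$ is semidefinite. Indeed, it vanishes when $z$ and $w$ lie in different half-planes, and on each half-plane it is $\operatorname{Im}s(i)$ times a positive kernel. We rule this out by counting negative eigenvalues.

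By the symmetry $H\mapsto-H$, it suffices to treat $E<0$. Write $O_1(x)$ for a random function $Y(E)$ with $\int_{-E_0}^0\mathbb E|Y(E)|\,dE\le Cx$.

### 4.1. A grid model

For $M\ge n$, use the grid $\vartheta_x=\pi(x-\frac12)/M$, $x\in\mathbb Z_{2M}$, with uniform probability measure. Polynomials of degree $<n$ embed isometrically in $L^2$ of the grid. Let $P$ be their projection.

For a real function $d$ on the grid, $\sqrt{2M/n}\,PdP$ acts on this subspace as the Toeplitz matrix with entries $(2Mn)^{-1/2}\sum_xd_xe^{-il\vartheta_x}$. We use two choices of $d$.

- If $d$ is even, with independent standard Gaussian values on the upper half circle, the matrix has the law of $H_n$.
- If all $d_x$ are independent standard Gaussians, we get a Hermitian Toeplitz matrix $H_n^{\mathbb C}$ with independent Gaussian diagonals of variance $1/n$. Its law does not depend on $M$.

The extra zero eigenvalues play no role, since $E<0$.

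**Lemma 4.2.** Let $1\le k\le n/4$ and $n'=n-2k$. There is a deterministic function $\varrho(E)\in[c,\frac34]$ such that
$$\mathbb EN(H_n^{\mathbb C})-\mathbb EN\big(\sqrt{n'/n}\,H_{n'}^{\mathbb C}\big)=2k\varrho(E)+O_1(\log n).$$

*Proof.* Write $\mathcal N_n(E)=\mathbb EN(H_n^{\mathbb C})$ and take $M=n$. We will use
$$\mathbb E\|dA\|_1\le\|A\|_1\quad\text{for deterministic }A,\tag{4.1}$$
which follows from the singular value decomposition whenever $\mathbb Ed_x^2\le1$.

*Approximate additivity.* After a diagonal unitary conjugation, $P$ has entries $\sin(\pi u/2)/(2n\sin(\pi u/2n))$, where $u=x-x'$ and $1\le x,x'\le2n$. Moreover,
$$\frac{\pi}{2n\sin(\pi u/2n)}=\frac1u+\frac1{2n-u}-\frac1{2n+u}+\frac{r(u/2n)}{2n},$$
with $r$ smooth on $(-2,2)$.

After reversing rows or columns, the second and third terms are Hilbert matrices $(1/(i+j-1))$ up to sign. These are positive and have trace $O(\log n)$. The last term has trace norm $O(1)$, as one sees by writing a smooth cutoff of $r$ as a Fourier integral. Entrywise multiplication by $\sin(\pi u/2)$ does not increase trace norm.

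So $P$ is within $O(\log n)$ in trace norm of the contraction $\Pi_{2n}=(\sin(\pi u/2)/\pi u)$. Hilbert matrices also give $\|\Pi_{2n}-\Pi_{2n'}\oplus\Pi_{4k}\|_1=O(\log n)$. By (4.1) and Lidskii's inequality,
$$\mathcal N_n=\mathcal N_{n'}+\mathcal N_{2k}+O_1(\log n).$$
We may therefore take
$$2k\varrho(E)=\mathcal N_{2k}(E)+\big[\mathcal N_{n'}(E)-\mathcal N_{n'}(E\sqrt{n/n'})\big].\tag{4.2}$$

*The first term of (4.2).* By symmetry, $\mathcal N_m(E)\le m/2$. In the Fourier basis, the diagonal entries of $H_m^{\mathbb C}$ are centered Gaussians of variance at least $2/3$. Convexity and Cauchy–Schwarz give
$$cm\le\mathbb E\operatorname{Tr}(E-H_m^{\mathbb C})_+\le\big(\mathcal N_m(E)\,\mathbb E\operatorname{Tr}(H_m^{\mathbb C})^2\big)^{1/2}=(m\,\mathcal N_m(E))^{1/2}.$$
Thus $ck\le\mathcal N_{2k}(E)\le k$.

*The second term of (4.2).* We use a weighted version of the spectral averaging argument of [SV1]. Consider a negative eigenvalue $\lambda$ of $\sqrt2PdP$ in size $n'$, with eigenvector $\psi$ normalized in $\ell^2$. Then $|\lambda|\le\sum_x|\sqrt2d_x|\,|\psi(x)|^2$.

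Any centered Gaussian density $\varphi$ satisfies $|p|\varphi(p)\le(2\pi e)^{-1/2}<\frac14$. Spectral averaging at each of the $2n'$ sites gives
$$\mathbb E\sum_{\lambda\in\mathcal I}|\lambda|\le n'|\mathcal I|/2$$
for every interval $\mathcal I\subset(-\infty,0)$. So the bracket in (4.2) lies between $0$ and $\frac{n'}2(\sqrt{n/n'}-1)\le k/2$. ∎

### 4.2. Locality of the eigenvalue count

**Lemma 4.3.** Let $Z_1,Z_2$ be unitary matrices, $\|A\|\le1$, and $\operatorname{rank}(Z_1A-AZ_2)\le2$. For $\varphi\in C^2(\mathbb T)$ and $0<\delta\le1$,
$$\|\varphi(Z_1)A-A\varphi(Z_2)\|_1\le C\big(\delta\|\varphi''\|_{L^1}+\|\varphi'\|_{L^1}+\delta^{-1}\|\varphi\|_{L^1}\big).$$

*Proof.* We use the Helffer–Sjöstrand formula. Extend $\varphi$ by
$$\tilde\varphi(e^{i(\vartheta+iu)})=(\varphi(\vartheta)+iu\varphi'(\vartheta))\,\eta(u/\delta),$$
where $\eta$ is a smooth cutoff equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. By the Cauchy–Pompeiu formula,
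$$\varphi(Z)=-\pi^{-1}\int\bar\partial\tilde\varphi(\zeta)\,(\zeta-Z)^{-1}\,d^2\zeta.$$
The matrix $(\zeta-Z_1)^{-1}A-A(\zeta-Z_2)^{-1}$ has rank at most $2$ and norm at most $C/|u|$. On $|u|\le2\delta$,
$$|\bar\partial\tilde\varphi|\le C|u\varphi''|+C1_{|u|\ge\delta}\big(|\varphi|/\delta+|\varphi'|\big).$$
Integrating proves the lemma. ∎

Condition on $(\theta,y)$ and fix a large integer $K$. Put $k=K\lceil1/(Ky)\rceil$, and let $M\in[n,2n]$ be a multiple of $k$. Constants in this subsection do not depend on $K$.

For $j\in\mathbb Z_k$ let
$$e_j(\omega)=k^{-1/2}\sum_{l=0}^{k-1}e^{-2\pi ijl/k}\omega^l,$$
and let $Q_j$ project onto the span of $e_j$ and $\omega^{n-k}e_j$. Note that $JQ_jJ=Q_{-j}$. For $S\subset\mathbb Z_k$, put
$$Q_S=\sum_{j\in S}Q_j,\qquad A(d,S)=\sqrt{2M/n}\,(P-Q_S)\,d\,(P-Q_S),\qquad N(d,S)=N(A(d,S)).$$
The projection $Q=Q_{\mathbb Z_k}$ selects the first and last $k$ coefficients.

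For an interval $I\subset\mathbb Z_k$ of length at most $K^2$, let $\hat I$ be the arc spanned by the nodes $2\pi j/k$, $j\in I$, extended by $\pi/k$ at each end. Define
$$D_I=N(d1_{\hat I},\emptyset)-N(d1_{\hat I},I).$$
By interlacing, $0\le D_I\le2|I|$. It depends on $d$ only through its values on $\hat I$.

**Lemma 4.4.** (a) For either choice of $d$, and for $S$ disjoint from $I$,
$$N(d,S)-N(d,S\cup I)=D_I+O_1(\sqrt{|I|}).$$

(b) Let $d$ be even and let $\hat I$ avoid $0$ and $\pi$. Let $D_I^\pm$ be the contribution of the eigenspace $J=\pm1$ to $N(d,\emptyset)-N(d,I\cup-I)$. Then $D_I^\pm=D_I+O_1(\sqrt{|I|})$.

*Proof.* We use the rotation trick from relative index theory [Bu]. Write $A\approx A'$ if $\mathbb E\|A-A'\|_1\le C\sqrt{|I|}$.

Choose a smooth $\chi$ supported in $\hat I$ that equals $\pi/2$ from the first node of $I$ to the last, with $|\chi^{(r)}|\le Ck^r$ for $r\le2$. Put $\mathsf c=\cos\chi$ and $\mathsf s=\sin\chi$.

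Let $Z$ be multiplication by $\omega$, and let $Z'=\sum_je^{2\pi ij/k}Q_j+1-Q$. Then $ZP-PZ$ has rank at most $2$. So does $ZQ-QZ'$, because
$$Ze_j=e^{2\pi ij/k}\big(e_j+k^{-1/2}(\omega^k-1)\big).$$
Apply Lemma 4.3 to $\mathsf s$ and $\mathsf c-1$ with $\delta=\sqrt{|I|}/k$. For $\varphi\in\{\mathsf c,\mathsf s\}$ and any $S'\subset\mathbb Z_k$, we obtain
$$\varphi P\approx P\varphi,\qquad\varphi Q_{S'}\approx\sum_{j\in S'}\varphi(2\pi j/k)Q_j\approx Q_{S'}\varphi.$$
In particular, $\mathsf cQ_I\approx0$ and $\mathsf sQ_S\approx0$.

(a) Let $d'=d1_{\hat I}$, so that $\mathsf sd=\mathsf sd'$. By (4.1), $\mathsf c$ and $\mathsf s$ commute up to $\approx$ with every $A(d,\cdot)$ and $A(d',\cdot)$, and
$$\begin{aligned}\mathsf cA(d,S)&\approx\mathsf cA(d,S\cup I),&\qquad\mathsf cA(d',I)&\approx\mathsf cA(d',\emptyset),\\ \mathsf sA(d,S)&\approx\mathsf sA(d',\emptyset),&\mathsf sA(d',I)&\approx\mathsf sA(d,S\cup I).\end{aligned}$$
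So the unitary $\left(\begin{smallmatrix}\mathsf c&\mathsf s\\-\mathsf s&\mathsf c\end{smallmatrix}\right)$ conjugates $A(d,S)\oplus A(d',I)$ to $A(d,S\cup I)\oplus A(d',\emptyset)$, up to $\approx$. Lidskii's inequality gives (a).

(b) Conjugation by $J$ gives $D_{-I}=D_I$. Using (a) twice, we get $D_I^++D_I^-=2D_I+O_1(\sqrt{|I|})$.

Now replace $\chi$ by $\chi(\vartheta)-\chi(-\vartheta)$. Then $\mathsf c$ commutes with $J$ and $\mathsf s$ anticommutes with it. Put $A_0=A(d,\emptyset)$, $A_1=A(d,I\cup-I)$ and $J_\pm=(1\pm J)/2$. The same commutator estimates, with $\mathsf cA_0\approx\mathsf cA_1$, give
$$(\mathsf c+i\mathsf s)(A_0J_++A_1J_-)\approx(A_1J_++A_0J_-)(\mathsf c+i\mathsf s).$$
Since $\mathsf c+i\mathsf s$ is unitary, $D_I^+-D_I^-=O_1(\sqrt{|I|})$. ∎

### 4.3. Proof of Proposition 4.1

*The index of a finite section.* First take all $d_x$ independent. Rotation by $2\pi/k$ preserves the grid. So, for each $E$, the variables $D_I$ for disjoint intervals of length $K$ are independent and identically distributed.

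Partition $\mathbb Z_k$ into such intervals and telescope Lemma 4.4(a). The matrix $A(d,\mathbb Z_k)$ is a copy of $\sqrt{n'/n}\,H^{\mathbb C}_{n'}$ together with a zero block. Since $k\gg\log n$, Lemma 4.2 shows that the common mean is $2K\varrho(E)+O_1(\sqrt K)$.

Now let $I$ have length $K^2$ and start at $\lfloor k\theta/2\pi\rfloor$. By Lemma 4.4(a), $D_I$ is a sum of $K$ of these variables, up to $O_1(K^{3/2})$. Each of them lies in $[0,2K]$, so the sum has standard deviation at most $K^{3/2}$. Hence
$$D_I=2K^2\varrho(E)+O_1(K^{3/2}).\tag{4.3}$$

With probability tending to $1$, the arc $\hat I$ avoids $0$ and $\pi$. In that case $D_I$ has the same law for even $d$, to which we now return. Let $\Gamma$ be the matrix of $R$ on the $2K^2$ orthonormal vectors
$$u_j=(e_j+\sigma Je_j)/\sqrt2,\qquad j\in I\cup-I.$$
By additivity of inertia under Schur complements, $\Gamma$ has exactly $D_I^\sigma$ negative eigenvalues. By (4.3), Lemma 4.4(b), the bound $c\le\varrho\le\frac34$ and Markov's inequality,
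$$\limsup_n\mathbb P(\Gamma\text{ is definite})\le CK^{-1/2}.\tag{4.4}$$

*Passage to the limit.* Let $p$ be the probability that the kernel $g(z,\bar w)$ is semidefinite, and fix a small $\eta>0$.

Remove the phase $e^{-il\theta}$ from the $l$th coefficient and rescale by $\tau=ly$. Then $\sqrt y\,\mathsf k_{\omega(z)}$ becomes $e^{-i\tau\bar z}$, for $z\in\mathbb H$. The vector $e_j$, for $j\in I$, becomes asymptotically $e^{-iu\tau}1_{[0,1]}(\tau)$ with $|u|\le C_K$. The first family has dense span in $L^2(0,\infty)$, and the second is compact.

Take Riemann sums, use complex conjugation for $j\in-I$, and project onto $V$. For large $n$, each $u_j$ is then within $\eta$ of a combination of the vectors $\sqrt y\,\kappa_{\omega(z)}$. Here $z$ ranges over a fixed finite set and the coefficients are bounded independently of $n$.

Let $\Gamma'$ be the matrix of $R$ on these combinations. By weak convergence of $g_n$, with probability at least $p-o(1)$ it is within $\sqrt\eta$ of a semidefinite matrix. By Lemma 2.1, outside probability $C_K\eta^{1/4}$,
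$$\|\Gamma-\Gamma'\|\le\sqrt\eta\quad\text{and}\quad\|\Gamma^{-1}\|<1/(2\sqrt\eta).$$
When all these events hold, $\Gamma$ is definite. By (4.4), $p\le CK^{-1/2}+C_K\eta^{1/4}$. Let $\eta\to0$ and then $K\to\infty$. ∎

## 5. The exponent lies strictly between 0 and 1/2

Fix a mesoscopic limit. Let $\mathcal D$ be a countable dense subset of $\{\alpha\in\mathbb H:\operatorname{Re}\alpha\ne0\}$. Almost sure consequences of Proposition 3.1 for $(f,g)$ hold for all $\alpha\in\mathcal D$ simultaneously.

**Proposition 5.1.** Almost surely $\gamma>0$.

*Proof.* We work on the invariant event $\{\gamma=0\}$. There $f$ has no zeros, so $s$ is holomorphic on $\mathbb H$.

*The function $s$ takes each real value at most once.* By (2.7) and Borel–Cantelli, $|g(z_m,\bar\alpha)|\le e^{-|m|/4}$ for all sufficiently negative $m$. Since $|f(z_m)|=e^{o(|m|)}$, we get $f_\alpha(z_m)/f(z_m)\to1$ as $m\to-\infty$.

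So $f_\alpha$ is a nonzero multiple of $f^\flat$, and $f^\flat$ has exponent $0$. By Lemma 2.3 applied to $f^\flat$, the function $f_\alpha$ has no zeros. By (2.8), this means that
$$s(z)-\overline{s(\alpha)}-\frac{\operatorname{Im}s(\alpha)}{\operatorname{Im}\alpha}(z-\bar\alpha)$$
has no zero in $\mathbb H\setminus\{\alpha\}$.

Suppose $s(\alpha_0)$ is real, and let $\alpha\to\alpha_0$ in $\mathcal D$. The displayed function converges locally uniformly to $s-s(\alpha_0)$, which is nonconstant. By Hurwitz's theorem, its only zero is $\alpha_0$. This zero is simple, since otherwise nearby real values would be taken at two points.

*The function $s$ has a boundary limit.* View $\Psi=(s-s(i))/(s-\overline{s(i)})$ as a function on the disc, with $i$ sent to $0$. It takes each unimodular value at most once, and takes none near $0$. Cartan's identity shows that $\Psi$ has bounded characteristic. Hence $s$ has a finite nontangential limit at almost every real point. By Fubini's theorem and translation invariance, it a.s. has such a limit $s_0$ at $0$.

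*That limit can be neither real nor nonreal.* The sequence
$$-\log|\operatorname{Im}s(z_m)|=2\log|f(z_m)|-\log|\hat g(z_m)|$$
has stationary integrable increments and linear growth rate $2\gamma=0$. By Kesten's lemma it does not tend to $+\infty$. So $s_0$ is not real.

Then, for each fixed $z\in\mathbb H$, the stationary sequence
$$\frac{s(e^{-m}z)-s(z_m)}{\operatorname{Im}s(z_m)}$$
tends to $0$ on the invariant event $\{\gamma=0\}$. It must therefore vanish on that event, so $s$ is constant. By Proposition 4.1 the event is null. ∎

**Proposition 5.2.** Almost surely $\gamma<\frac12$.

*Proof.* The sequences $\hat g(z_m)$ and $\hat g^\flat(z_m)$ are both stationary. For each of them, the Cesàro means of its arctangent have the same limit as $m\to+\infty$ and as $m\to-\infty$.

In Proposition 3.1, the factor $|(z_m-\bar\alpha)/(z_m-\alpha)|$ tends to $1$ at both ends, and $\rho_\alpha$ has constant sign. So
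$$\big|\arctan\hat g(z_m)-\arctan\big(\hat g(z_m)-\rho_\alpha(z_m)\big)\big|\tag{5.1}$$
has the same Cesàro limit $\Theta(\alpha)$ in both directions. By (2.8),
$$|\rho_\alpha(z)|=\frac{\operatorname{Im}\alpha}{|\operatorname{Im}s(\alpha)|}\cdot\frac{\operatorname{Im}z\,|f(z)|^2\,|s(z)-\overline{s(\alpha)}|^2}{|z-\bar\alpha|^2}.\tag{5.2}$$

Work on $\mathcal E=\{\gamma=\frac12\}$. By Lemmas 2.3 and 2.4, $s$ has a pole in $\mathbb H$. Choose $\alpha_r\in\mathcal D$ tending to this pole, with $|\operatorname{Im}s(\alpha_r)|\to\infty$. We estimate $\Theta(\alpha_r)$ from each direction.

*The direction $m\to-\infty$.* Here $f(z_m)\to0$. Put $\Upsilon_m=e^{-m/2}|g(z_m,-i)|$. Inserting
$$f(z)\big(s(z)-\overline{s(\alpha)}\big)=\frac{(z+i)g(z,-i)}{f(-i)}+f(z)\big(s(-i)-\overline{s(\alpha)}\big)$$
into (5.2) gives, for fixed $\alpha$,
$$|\rho_\alpha(z_m)|\le\frac{\operatorname{Im}\alpha}{|\operatorname{Im}s(\alpha)|}\big((1+o(1))\Upsilon_m+o(1)\big)^2.$$
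Expression (5.1) is at most $\pi|\rho_\alpha(z_m)|^{1/4}$. Therefore
$$\Theta(\alpha)\le\pi\Big|\frac{\operatorname{Im}\alpha}{\operatorname{Im}s(\alpha)}\Big|^{1/4}\liminf_{\ell\to\infty}\frac1\ell\sum_{m=1}^\ell\Upsilon_{-m}^{1/2}.$$
The liminf is a.s. finite, by (2.7) and Fatou's lemma. Hence $\Theta(\alpha_r)\to0$.

*The direction $m\to+\infty$.* Put $\eta_m=e^{-m/2}|f(z_m)|$. Here $\operatorname{Im}s(z_m)=\hat g(z_m)/|f(z_m)|^2\to0$. So (5.2) gives
$$|\rho_\alpha(z_m)|\ge(1-o(1))\frac{\operatorname{Im}\alpha\,|\operatorname{Im}s(\alpha)|}{|\alpha|^2}\,\eta_m^2.$$
For each large $r$, it follows that $|\rho_{\alpha_r}(z_m)|\ge\eta_m^2$ for all large $m$.

By (2.10), $\mathbb E[1_{\mathcal E}\log\eta_m]=0$. With (2.11), this bounds $\mathbb E[1_{\mathcal E}|\log\eta_m|]$ uniformly in $m\ge0$. Also $\mathbb E|\hat g(z_m)|^{1/2}\le C$.

By Fatou's lemma, a.s. on $\mathcal E$ there is a finite $\Lambda$ such that
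$$\{m\ge0:|\log\eta_m|\le\Lambda,\ |\hat g(z_m)|\le\Lambda\}$$
has upper density at least $\frac12$. For large $m$ in this set, (5.1) is at least a positive constant depending only on $\Lambda$. Hence $\liminf_r\Theta(\alpha_r)>0$.

The two conclusions contradict each other, so $\mathcal E$ is null. ∎

By Lemma 2.5(c), the bound (2.12) is now proved.

## 6. From the resolvent to eigenvectors

Put $\omega_*=e^{i\theta}$ and $u=R\kappa_{\omega_*}$.

**Lemma 6.1.** For each $\varepsilon>0$ there is $c'>0$ such that, for large $n$, with probability at least $1-2\varepsilon$,
$$n^{c'}\|u\|\le|u(\omega_*)|\le n^{1-c'}|u(0)|.\tag{6.1}$$

*Proof.* Work on the event in (2.12). By (2.1), $\|\kappa_{\omega_*}\|^2=n/2+O(1/|\sin\theta|)$. Lemma 2.1 then gives $|u(\omega_*)|=n^{1+o_P(1)}$. Since $|u(0)|=|F(\omega_*)|\ge n^c$, the second inequality follows.

For the first inequality we bound $\|u\|$. Consider the chain of points $\omega_0,\omega_1,\dots,\omega_{\lfloor L\rfloor},\omega_L,\omega_*$. By Lemma 2.5, $|F|\ge n^{-o_P(1)}$ at all of them. Apply (2.2) and (2.4) to consecutive points and sum. This gives $|\mathcal S(\omega_*)-\mathcal S(\omega_0)|\le n^{o_P(1)}$. Again by (2.2),
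$$(X-X(\omega_*))\,G(\cdot,\omega_*)=F(\omega_*)\left[\frac{(X-X(\omega_0))\,G(\cdot,\omega_0)}{F(\omega_0)}-\big(\mathcal S(\omega_*)-\mathcal S(\omega_0)\big)F\right].$$
By Lemma 2.1(a), $G(\cdot,\omega_0)$ and $F$ have $L^2(\mathbb T)$ norms $O_P(\sqrt n)$. The symmetry defining $V$ gives $|u|=|G(\cdot,\omega_*)|$. Hence
$$\|(X-X(\omega_*))\,u\|\le n^{1/2+o_P(1)}|F(\omega_*)|\le n^{1-c+o_P(1)}.$$

The set $\Omega=\{\omega\in\mathbb T:|X(\omega)-X(\omega_*)|\le n^{-c/2}\}$ has measure at most $Cn^{-c/4}$. The last display gives $\|1_{\Omega^c}u\|\le n^{1-c/2+o_P(1)}$.

The restriction map $V\to L^2(\Omega)$ has squared Hilbert–Schmidt norm at most $n|\Omega|$. So Lemma 2.1(a) gives $\|1_\Omega u\|=O_P(n^{1-c/8})$. Thus (6.1) holds with $c'=c/9$. ∎

### Proof of Theorem 2

Fix $\theta$. On $V$, the Toeplitz matrix with entries $\cos l\theta$ acts as $\kappa\kappa^*$, where $\kappa=\kappa_{\omega_*}$. Decompose the Gaussian vector $(a_l)_{l<n}$ along the direction $(\cos l\theta)_{l<n}$. This gives
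$$H|_V=H^\perp+p\,\kappa\kappa^*,$$
where $p$ is Gaussian, independent of $H^\perp$, with variance at least $n^{-2}$. In particular, its density is at most $n$.

If $E\notin\operatorname{spec}H^\perp$, an eigenvector with eigenvalue $E$ is parallel to $(H^\perp-E)^{-1}\kappa$. So is $(H^\perp+p\kappa\kappa^*-E)^{-1}\kappa$, for every $p$ for which it is defined.

Condition (6.1) depends only on $\theta$ and on the line spanned by $u$. Spectral averaging in $p$, followed by averaging over $H^\perp$ and $\theta$, therefore gives
$$\mathbb Q_n\big(v_j\in V,\ |\lambda_j|\le E_0,\ v_j\text{ violates (6.1)}\big)\le2E_0\,\mathbb P\big(u\text{ violates (6.1)}\big).$$

Also $\mathbb Q_n(|\lambda_j|>E_0)\le2/E_0^2$. Choose $E_0$ large, and then apply Lemma 6.1 for both signs $\sigma$ with a sufficiently small error. We obtain $c'>0$ such that $v_j$ satisfies (6.1) with $\mathbb Q_n$-probability at least $1-\varepsilon/2$.

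Finally, $\sum_j|v_j(0)|^2=1$ and $j$ is uniform. So $|v_j(0)|^2\le n^{-1+c'}$ outside probability $n^{-c'}$. Together with (6.1), this gives
$$n^{2c'}\le|v_j(e^{i\theta})|^2\le n^{1-c'}.\qquad∎$$

### Proof of Theorem 1

Let $\mu_j=|v_j(e^{i\theta})|^2d\theta/2\pi$ and $\Omega_j=\{\theta:n^c\le|v_j(e^{i\theta})|^2\le n^{1-c}\}$. Fix a small $\delta\le\varepsilon$, and take $c$ from Theorem 2 with error $\delta^3$. By Markov's inequality, with probability at least $1-\delta$, all but $\delta n$ indices satisfy $\mu_j(\Omega_j)\ge1-\delta$. Fix such a $j$.

The de la Vallée Poussin kernel reproduces polynomials of degree $<n$ and is bounded by $Cn/(1+n^2\theta^2)$ on $[-\pi,\pi]$. By Cauchy–Schwarz, every $1/n$-separated set $S$ of angles satisfies
$$\frac1n\sum_{\vartheta\in S}|v_j(e^{i\vartheta})|^2\le C\int w_S\,d\mu_j,\qquad w_S(\theta)=\sum_{\vartheta\in S}\frac1{1+n^2\operatorname{dist}(\theta,\vartheta)^2}.\tag{6.2}$$
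Here $w_S\le C$ and $\int w_S\,d\theta\le C|S|/n$.

For property 1, let $S$ be a set of at most $n^{c/2}$ of the angles $-\pi x/n$. Split the integral in (6.2) between $\Omega_j$ and its complement. The $\psi_j$-mass of $S$ is then at most $Cn^{-c/2}+C\delta$.

For property 2, (6.2) shows that a maximal $1/n$-separated subset of $\Omega_j$ has at most $Cn^{1-c}$ points. Let $S$ consist of the angles $-\pi x/n$ within distance $n^{c/4-1}$ of $\Omega_j$. Then $|S|\le Cn^{1-3c/4}$.

Let $S'$ consist of the remaining angles $-\pi x/n$. On $\Omega_j$ we have $w_{S'}\le Cn^{-c/4}$. So the $\psi_j$-mass of $S'$ is at most $Cn^{-c/4}+C\delta$.

Taking $\delta$ small proves Theorem 1, with exponent $c/2$. ∎
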